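# Beating the Graham–Sloane bound by repairing colourings of Cartesian products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A(n,4,w)$ be the largest size of a binary code with length $n$, constant weight $w$ and minimum distance $4$. Graham and Sloane proved in 1980 that $A(n,4,w)\ge\frac1n\binom nw$. We show that this is not asymptotically tight at any density $w/n\to\rho\in(0,1)$. Near $\rho=1/2$ we improve it by a factor greater than $1.02$. The construction also shows that the Varshamov–Tenengolts codes are not asymptotically optimal for one asymmetric error. It improves the Knuth–Graham–Sloane lower bound on the logarithm of the number of matroids, and the Katona–Tarján lower bound for $V$-free families. The main tool is a general repair theorem for colourings of Cartesian powers.

## 1. Introduction

### Additive colourings

Pór and Wood [15] colour a Cartesian product $G_1\square\cdots\square G_N$ by a weighted sum $\sum_i s_ic_i(v_i)$ of colourings of the factors. The weights are chosen so that the colour difference along an edge identifies the coordinate that changed. If each $c_i$ changes by at most $k$ along an edge, they obtain distance-two, star and acyclic colourings with $O(Nk\log k)$ colours for large $N$.

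The order of magnitude in that problem is easy to settle. For a prime $p>\max(k,N)$, the pair
$$\Big(\sum_i c_i(v_i)\bmod (2k+1),\ \ \sum_i i\,c_i(v_i)\bmod p\Big)$$
identifies both the coordinate and the change in $c_i$. It uses $O(k^2+Nk)$ colours, matching the worst-case lower bounds in [15].

The harder question is whether this way of colouring is asymptotically best possible. It reserves private colour differences for every coordinate, whether or not that coordinate can move at the current vertex. The classical test case is the Johnson graph.

### Previous results

The Johnson graph $J(n,w)$ has the $w$-subsets of $[n]$ as vertices, two being adjacent when they share $w-1$ elements. Its independence number is $A(n,4,w)$. For $1\le w\le n/2$,
$$\frac1n\binom nw\ \le\ A(n,4,w)\ \le\ \frac1{n-w+1}\binom nw. \tag{1}$$
The upper bound is Johnson's [8]. The lower bound is due to Graham and Sloane [7] and comes from the additive colouring $x\mapsto\sum_{i\in x}i\bmod n$.

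Partitioning constructions give better codes and colourings for many particular parameters [2, 3, 5]. To my knowledge, neither side of (1) has been improved by a constant factor when $w/n\to\rho\in(0,1/2]$.

At $w=n/2$ the gap in (1) is a factor of two. The same gap appears in three other problems.

* Let $a_n$ be the largest size of a binary code of length $n$ that corrects one asymmetric error $1\to0$. Then
$$\frac{2^n}{n+1}\le a_n\le(2+o(1))\frac{2^n}{n}.$$
The lower bound is due to Varshamov and Tenengolts [17]; see also [4, 10].
* Let $m_n$ be the number of matroids on $[n]$. Then
$$\frac1n\binom n{\lfloor n/2\rfloor}\le\log_2m_n\le\frac{2+o(1)}n\binom n{\lfloor n/2\rfloor}.$$
The lower bound combines Knuth's argument [11] with (1). The upper bound is due to Bansal, Pendavingh and van der Pol [1]; see also [14].
* Let $\mathrm{La}(n,V)$ be the largest size of a family of subsets of $[n]$ in which no member is properly contained in two others. Katona and Tarján [9] showed that
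$$1+\frac{1-o(1)}n\le \mathrm{La}(n,V)\Big/\binom n{\lfloor n/2\rfloor}\le1+\frac2n.$$

### New results

**Theorem 1.** Fix $0<\rho\le1/2$ and $t>0$, and put
$$\delta=\frac{\rho}{256\ln(1/\rho)}.$$
For all sufficiently large $n$ and all $w$ with $\rho n\le w\le(1-\rho)n$,
$$A(n,4,w)\ \ge\ \frac{1+\delta}{n}\binom nw.$$
Moreover, after deleting at most an $n^{-t}$ fraction of its vertices, $J(n,w)$ can be properly coloured with at most $n/(1+\delta)$ colours. If $\rho\ge0.48$, both statements hold with $\delta=0.0202$.

By (1), $\delta$ cannot exceed $\rho/(1-\rho)$. So its dependence on $\rho$ is optimal up to a factor $O(\log(1/\rho))$.

**Corollary 2.** For all sufficiently large $n$,
$$a_n\ge1.02\,\frac{2^n}{n},\qquad \log_2m_n\ge\frac{1.02}{n}\binom n{\lfloor n/2\rfloor},\qquad \mathrm{La}(n,V)\ge\Big(1+\frac{1.02}n\Big)\binom n{\lfloor n/2\rfloor}.$$

The proof has two parts. One part saves a single colour in every layer of a cube except the two layers where this is impossible.

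**Theorem 3.** If $b=12\cdot2^k$ with $k\ge0$, then $\chi(J(b,w))\le b-1$ for all $w\notin\{1,b-1\}$.

The exceptional layers are complete graphs $K_b$. So $b-1$ colours suffice in every layer once two words of $\{0,1\}^b$ are removed. We would like to cut a long word into blocks of length $b$ and save one colour per block. The obstacle is that a typical long word contains linearly many removed blocks.

The other part, the repair theorem in Section 2, overcomes this obstacle. It applies to Cartesian powers of any bipartite graph or digraph. Its error-squaring recursion follows the pattern of threshold theorems in fault-tolerant computation, such as [6].

Theorem 3 uses two published facts.

* **(F1)** $\chi(J(12,w))\le11$ for $2\le w\le6$. See Brouwer and Etzion [2, Table 4]; the table is reproduced in arXiv:2009.13644.
* **(F2)** If $v\equiv1,3\pmod6$ and $v>7$, then the triples of a $v$-set can be partitioned into $v-2$ Steiner triple systems (Lu [12], Teirlinck [16]). In particular, $\chi(J(v,3))\le v-2$.

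## 2. The repair theorem

Let $D$ be a finite digraph with vertex set $V$. Two distinct vertices *conflict* if they have a common in-neighbour in $D$. A colouring of a subset $U\subseteq V$ is *separating* if conflicting vertices of $U$ receive different colours. The common in-neighbour need not lie in $U$.

The Cartesian power $D^N$ has vertex set $V^N$. Each of its arcs changes one coordinate along an arc of $D$. There are two main examples.

* If $D$ is an undirected graph, with every edge directed both ways, then a proper separating colouring is a distance-two colouring.
* The *directed cube* $\vec Q_n$ is the $n$th power of the arc $0\to1$. A colouring of $\vec Q_n$ is separating exactly when it properly colours each layer $J(n,w)$.

From now on $D$ is bipartite, with a map $\pi:V\to\mathbb F_2$ that changes along every arc. Its powers are then bipartite too. Distances are measured in the underlying undirected graph.

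Call $(D,Z)$, where $Z\subseteq V$, a *$d$-seed* if

* $V\setminus Z$ has a separating colouring with $d$ colours, and
* $V$ has a separating colouring with $3d$ colours.

Fix a probability measure $\mu$ on $V$ and a number $0<\theta<1$. With the convention $\theta^\infty=0$, define
$$\Phi(Z)=\sum_{v\in V}\mu(v)\,\theta^{\operatorname{dist}(v,Z)}.$$
Note that $\mu(Z)\le\Phi(Z)$. In powers of $D$ we use the product measure and the same $\theta$.

**Lemma 4 (squaring).** Let $(D,Z)$ be a $d$-seed, let $q\ge8$ be a power of two, and put $M=q-4$. Define
$$Z'=\{x\in V^M:\ \operatorname{dist}(x_i,Z)+\operatorname{dist}(x_j,Z)\le3\text{ for some }i\ne j\}.$$
Then $(D^M,Z')$ is a $qd$-seed, and
$$\Phi(Z')\le\tfrac12q^2\theta^{-3}\,\Phi(Z)^2.$$

*Proof.* Let $R$ consist of $Z$ together with all neighbours of those $v\in Z$ that have $\pi(v)=1$. Every vertex of $R$ is within distance one of $Z$. Call an arc of $D$ *exceptional* if it has an end in $R$, and *ordinary* otherwise.

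A vertex of $R$ with $\pi=1$ lies in $Z$, so all its neighbours lie in $R$. Hence, if an arc has exactly one end in $R$, that end has $\pi=0$ and the other end has $\pi=1$. Put $\pi^*=1$ on $R$ and $\pi^*=\pi$ outside $R$. Then $\pi^*$ changes along every ordinary arc and is constant along every exceptional arc.

Let $W$ be an $\mathbb F_2$-vector space of size $q$, and let $E$ be a subspace of size $4$. List $W\setminus E$ as $\alpha_1,\dots,\alpha_M$. Use the $d$-colouring on $V\setminus R$, with palette $\{0\}\times\mathbb Z_d$. Use the $3d$-colouring on $R$, with palette $(E\setminus\{0\})\times\mathbb Z_d$. Together these give a separating colouring
$$(z,c):V\to E\times\mathbb Z_d$$
of all of $V$, with $z=0$ outside $R$. Now define
$$h(x)=\Big(\sum_{i=1}^M\big(\pi^*(x_i)\alpha_i+z(x_i)\big),\ \sum_{i=1}^Mc(x_i)\Big)\in W\times\mathbb Z_d.$$
Along an ordinary arc in coordinate $i$, the first component of $h$ changes by $\alpha_i$. Along an exceptional arc in any coordinate, it changes by an element of $E$. Thus the exceptional arcs of all the coordinates share four differences.

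Suppose that $x\ne x'$ and $h(x)=h(x')$, and that $y\to x$ and $y\to x'$ are arcs in coordinates $i$ and $j$ respectively. By the previous paragraph, either both arcs are ordinary and $i=j$, or both are exceptional.

If $i=j$, then in either case $\pi^*(x_i)=\pi^*(x'_i)$. It follows that $(z,c)(x_i)=(z,c)(x'_i)$. This is impossible, because $x_i$ and $x'_i$ conflict.

So $i\ne j$ and both arcs are exceptional. Since $x'_i=y_i$, one of $x,x'$ has its $i$th coordinate in $R$. Since $x_j=y_j$, both have their $j$th coordinate within distance one of $R$. Therefore one of $x,x'$ lies in $Z'$. This proves that $h$ is separating on $V^M\setminus Z'$.

If $c':V\to\mathbb Z_{3d}$ is separating, then
$$x\mapsto\Big(\sum_i\pi(x_i)\alpha_i,\ \sum_ic'(x_i)\Big)$$
is a separating colouring of all of $V^M$ with $3qd$ colours. Hence $(D^M,Z')$ is a $qd$-seed.

Finally, by the triangle inequality, each $x\in V^M$ has coordinates $i<j$ with
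$$\operatorname{dist}(x_i,Z)+\operatorname{dist}(x_j,Z)\le3+\operatorname{dist}(x,Z').$$
Consequently
$$\theta^{\operatorname{dist}(x,Z')}\le\theta^{-3}\sum_{i<j}\theta^{\operatorname{dist}(x_i,Z)}\theta^{\operatorname{dist}(x_j,Z)}.$$
Taking expectations gives the bound on $\Phi(Z')$. ∎

**Theorem 5 (repair).** Let $(D,Z)$ be a $d$-seed. Let $q\ge16$ be a power of two such that
$$4q^2\theta^{-3}\,\Phi(Z)\le1. \tag{2}$$
Let $t,\varepsilon>0$ and $N\ge N_0(q,t,\varepsilon)$. Then some set $U\subseteq V^N$ of measure at least $1-N^{-t}$ has a colouring that is proper and separating in $D^N$ and uses at most
$$\frac{1+\varepsilon}{1-8/q}\,dN$$
colours.

*Proof.* For $k\ge1$ put
$$q_k=2^{k-1}q,\qquad M_k=q_k-4,\qquad L_k=M_1\cdots M_k,\qquad d_k=d\,q_1\cdots q_k.$$
Start with $Z_0=Z$ and apply Lemma 4 with $q_1,q_2,\dots$ in turn. This gives $d_k$-seeds $(D^{L_k},Z_k)$. Since $\sum_k4/q_k=8/q$,
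$$d_k=dL_k\prod_{j\le k}(1-4/q_j)^{-1}\le\frac{dL_k}{1-8/q}. \tag{3}$$

Put $u_k=2q_{k+1}^2\theta^{-3}\Phi(Z_k)$. Condition (2) says that $u_0\le1/2$, and Lemma 4 gives
$$u_k\le 8q_k^2\theta^{-3}\cdot\tfrac12q_k^2\theta^{-3}\Phi(Z_{k-1})^2=u_{k-1}^2.$$
So $Z_k$ has measure at most $u_k\le2^{-2^k}$.

Given a large $N$, choose $k$ with $L_{k+1}\le N<L_{k+2}$, and put $M=\lceil N/L_k\rceil$. Then $M_{k+1}\le M\le M_{k+1}M_{k+2}$. Hence $M\to\infty$ and $ML_k=(1+o(1))N$.

Write a vertex of $D^{ML_k}$ as $(x_1,\dots,x_M)$ with blocks $x_i\in V^{L_k}$. Discard it if some block lies in $Z_k$. The discarded set has measure at most $M2^{-2^k}$. This is less than $N^{-t}$ for large $N$, because $\log N=O_q(k^2)$.

Let $c_k$ be a separating colouring of $V^{L_k}\setminus Z_k$ by $\mathbb Z_{d_k}$, and let $\pi_k$ be the bipartition map of $D^{L_k}$. By Östergård's theorem [13], the hypercube $Q_M$ has a distance-two colouring $g$ with $(1+o(1))M$ colours. Give each remaining vertex the colour
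$$\Big(g\big(\pi_k(x_1),\dots,\pi_k(x_M)\big),\ \sum_ic_k(x_i)\Big). \tag{4}$$
The first component distinguishes adjacent vertices, and also conflicting vertices that differ in two blocks. The second distinguishes conflicting vertices that differ in one block. By (3), the number of colours is as claimed.

It remains to fix the $ML_k-N$ surplus coordinates. By averaging, some choice leaves a discarded set of measure at most $N^{-t}$ in $D^N$. ∎

When $D$ is a directed cube, the first component of (4) can be replaced by $\sum_i i\,|x_i|\bmod(M+1)$, where $|x_i|$ is the weight of the block. So Theorem 1 and Corollary 2 do not depend on [13].

## 3. Saving one colour

We prove Theorem 3 by doubling the length, using the standard decomposition behind the partitioning construction [3, 5].

Split a $2m$-set into halves $X$ and $Y$. The *cell* $C_j$ of $J(2m,w)$ consists of the sets with exactly $j$ elements in $X$. It induces $J(m,j)\square J(m,w-j)$. By Sabidussi's theorem, its chromatic number is the larger of the chromatic numbers of the two factors. Edges between different cells join only consecutive cells.

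The difficult weight is $w=m-1$, where $C_0$ and $C_1$ each need $m$ colours. The next lemma handles this case.

**Lemma 6.** Let $m\ge12$ be divisible by $6$, and suppose that $\chi(J(m,3))\le m-1$. Then, in $J(2m,m-1)$, the subgraph induced by $C_0\cup C_1\cup C_2$ has a proper $(2m-1)$-colouring that uses at most $m$ colours on $C_2$.

*Proof.* Write the vertex $A\cup(Y\setminus B)$ as $(A,B)$, where $A\subseteq X$, $B\subseteq Y$ and $|B|=|A|+1$. A vertex $(A,B)\in C_j$ is adjacent to $(A',B')\in C_{j+1}$ exactly when $A\subset A'$ and $B\subset B'$.

Put $d=m-1$. Label both $X$ and $Y$ by $S\cup\{\infty\}$, where $|S|=d$. Let $\tau$ be a proper $d$-colouring of $J(m,3)$ on this set.

**Step 1: two edge colourings of $K_m$.** The map $f(k,l)=\tau(\{\infty,k,l\})$ is a proper $d$-edge-colouring of the complete graph on $S$. Since $d$ is odd, each colour misses exactly one vertex, and each vertex misses exactly one colour. Name each colour after the vertex it misses, and set $f(\infty,k)=k$. Now $f$ is a one-factorisation of the complete graph on $S\cup\{\infty\}$, with colour set $S$. In particular, $f(k,l)\notin\{k,l\}$ for $k,l\in S$.

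There are distinct $r,s\in S$ with
$$f(r,f(r,s))\ne s. \tag{5}$$
Otherwise the triples $\{r,s,f(r,s)\}$ would form a Steiner triple system on $S$, which is impossible because $d\equiv5\pmod6$.

Put $S'=S\setminus\{r,s\}$, and define $t$ by $f(s,t)=r$. Then $t\in S'$. Let $g$ agree with $f$ except that
$$g(\infty,r)=g(s,t)=\infty,\qquad g(\infty,s)=r.$$
The edges $\{\infty,r\}$ and $\{s,t\}$ are disjoint, and they are the edges of $f$-colour $r$ at $\infty$ and at $s$. So $g$ is a proper edge colouring with colour set $S\cup\{\infty\}$. In particular, $g(s,l)\ne r$ for $l\in S'$.

**Step 2: a permutation.** We claim that there is a permutation $\sigma$ of $S$ with no fixed points such that
$$\sigma(f(r,s))=r,\qquad \sigma(s)=f(r,s), \tag{6}$$
and, for every $l\in S'$,
$$\sigma(f(r,l))\ne l,\qquad \sigma(f(s,l))\ne f(r,l),\qquad \sigma(f(s,l))\ne f(r,g(s,l)). \tag{7}$$

View $\sigma$ as a perfect matching in $K_{d,d}$. The ban on fixed points and the three conditions in (7) each forbid a matching, because $f$ and $g$ are proper.

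The two edges prescribed by (6) are disjoint, and neither is a fixed point. The first is allowed by (7), because $f(r,s)$ differs from $f(r,l)$ and $f(s,l)$ for $l\in S'$. The second is allowed by (7) because of (5) and because $f(s,l)\ne s$.

Remove the ends of these two edges. The allowed edges then form a bipartite graph with parts of size $d-2$ and minimum degree at least $d-6\ge(d-2)/2$. Hall's theorem gives a perfect matching, which proves the claim.

**Step 3: a preliminary colouring.** We use two disjoint palettes $P$ and $Q$, each of size $d$, and one further colour, *white*. Call two of the colours of $Q$ *red* and *blue*.

*The cell $C_0$.* Colour $(\varnothing,\{\infty\})$ white. Colour the vertices $(\varnothing,\{k\})$, $k\in S$, bijectively from $Q$, so that $k=r$ is red and $k=t$ is blue.

*The cell $C_1$.* Identify $S\cup\{\infty\}$ with $\mathbb Z_m$ in any way, and $P$ with $\mathbb Z_m\setminus\{0\}$. If $i\ne g(B)$, give $(\{i\},B)$ the colour $i-g(B)\in P$. Colour the remaining vertex $v_B=(\{g(B)\},B)$

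* white if $\infty\notin B$,
* red if $B=\{\infty,l\}$ with $l\in S'$,
* blue if $B=\{\infty,r\}$ or $B=\{\infty,s\}$.

Since $g$ is proper, adjacent vertices of $C_1$ have different values of $i-g(B)$. So $C_1$ is properly coloured. No white $v_B$ has $\infty\in B$, no red $v_B$ has $r\in B$, and no blue $v_B$ has $t\in B$. Hence no edge between $C_0$ and $C_1$ is monochromatic.

*The cell $C_2$.* Choose a Latin square $L:S\times S\to Q$ in which $L(c,c)$ is red and $L(\sigma(c),c)$ is blue for all $c\in S$. It exists because two disjoint perfect matchings of $K_{d,d}$ extend to a one-factorisation. Give $(A,T)$ the colour $L(f(A),\tau(T))$. This is a proper colouring of $C_2$.

**Step 4: removing the remaining clashes.** Every monochromatic edge now joins a red or blue $v_B$ to a vertex of $C_2$. Let $I$ be the set of ends of these edges in $C_2$. We show that $I$ can be recoloured white.

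If $(A,T)\in I$, then $T=\{\infty,k,l\}$ for some $k,l\in S$, so $\tau(T)=f(k,l)$. Such a vertex is red when $f(A)=f(k,l)$, and blue when $f(A)=\sigma(f(k,l))$. It is adjacent to $v_{\{\infty,k\}}$ exactly when $g(\infty,k)\in A$. Since $f$ is a one-factorisation, the following table lists all of $I$. In the last two rows, $l\in S'$.

| $T\setminus\{\infty\}$ | red $A$ | blue $A$ |
|---|---|---|
| $\{k,l\}\subseteq S'$ | $\{k,l\}$ | none |
| $\{r,s\}$ | none | $\{\infty,r\}$, by (6) |
| $\{r,l\}$ | $\{r,l\}$ | $\{\infty,u\}$, where $u=\sigma(f(r,l))$ |
| $\{s,l\}$ | $\{s,l\}$ | $\{r,v\}$, where $f(r,v)=\sigma(f(s,l))$ |

*No listed $A$ contains $g(T\setminus\{\infty\})$.* For the red entries, this holds because $g(k,l)\in\{f(k,l),\infty\}$. For the blue entries:

* in row 2, $g(r,s)=f(r,s)\notin\{\infty,r\}$;
* in row 3, $g(r,l)=f(r,l)\notin\{\infty,u\}$, because $\sigma$ has no fixed points;
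* in row 4, $g(s,l)\ne r$ by Step 1, and $g(s,l)\ne v$ by (7).

Thus no vertex of $I$ is adjacent to a white vertex of $C_1$.

*The set $I$ is independent.* Adjacent vertices of $C_2$ have the same $T$ or the same $A$. By (6) and (7), we have $u\notin\{r,l\}$ in row 3 and $v\notin\{s,l\}$ in row 4. So two entries with the same $T$ have disjoint sets $A$, and are not adjacent.

Now suppose that $(A,T),(A,T')\in I$ are adjacent. They have different colours, say red and blue respectively. The table gives $A=T\setminus\{\infty\}$. Since $\infty\notin A$, the blue entry lies in row 4, where $A\cap T'=\varnothing$. Hence $T\cap T'=\{\infty\}$, which contradicts adjacency.

Recolouring $I$ white therefore gives a proper colouring with $2d+1=2m-1$ colours. Only white and the colours of $Q$ appear on $C_2$. ∎

**Proof of Theorem 3.** The case $b=12$ follows from (F1) and complementation. Assume the theorem for $m=12\cdot2^k$. By complementation, it suffices to colour $J(2m,w)$ with $2m-1$ colours for $2\le w\le m$.

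Call $C_j$ *heavy* if $j$ or $w-j$ lies in $\{1,m-1\}$, and *light* otherwise. Heavy cells are $m$-colourable, and light cells are $(m-1)$-colourable. Assign palettes as follows.

| | $j$ even | $j$ odd |
|---|---|---|
| light | $\{1,\dots,m-1\}$ | $\{m+1,\dots,2m-1\}$ |
| heavy | $\{1,\dots,m\}$ | $\{m,\dots,2m-1\}$ |

Consecutive cells have disjoint palettes unless both are heavy. Suppose that $C_j$ and $C_{j+1}$ are both heavy. Since $1$ and $m-1$ are odd, either $j$ and $w-j-1$ both lie in $\{1,m-1\}$, or $j+1$ and $w-j$ both do. So $w-1$ or $w+1$ lies in $\{2,m,2m-2\}$. In our range this forces $w=3$ or $w=m-1$.

If $w=3$, then $J(2m,3)$ is a subgraph of $J(2m+1,3)$, which is $(2m-1)$-colourable by (F2).

If $w=m-1$, colour $C_0\cup C_1\cup C_2$ by Lemma 6, naming the colours so that $C_2$ uses $\{1,\dots,m\}$. Exchange $X$ and $Y$, and colour $C_{m-1}\cup C_{m-2}\cup C_{m-3}$ in the same way, so that $C_{m-3}$ uses $\{m,\dots,2m-1\}$. The cells $C_3,\dots,C_{m-4}$ are light, and we give them the palettes in the table. Since $3$ is odd and $m-4$ is even, the colouring is proper. ∎

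## 4. Proofs of the main results

**Proof of Theorem 1.** Let $b=12\cdot2^k$, with $k$ chosen below. Let $Z\subseteq\{0,1\}^b$ consist of one word of weight $1$ and one word of weight $b-1$. By Theorem 3, every layer minus $Z$ is $(b-1)$-colourable, and every full layer is $b$-colourable. So $(\vec Q_b,Z)$ is a $(b-1)$-seed.

Let $\mu$ make the bits independent, each equal to $1$ with probability $p\in[\rho,1-\rho]$. Each bit differs from any prescribed value with probability at least $\rho$. Hence
$$\Phi(Z)\le2\big(1-(1-\theta)\rho\big)^b. \tag{8}$$
Put
$$\gamma=\frac b{b-1}\Big(1-\frac8q\Big).$$
We choose $b,q,\theta$, depending only on $\rho$, so that (2) holds and $\gamma>1+\delta$.

*The case $\rho\ge0.48$ and $\delta=0.0202$.* Take $b=48$, $q=2^{13}$ and $\theta=1/16$. By (8),
$$4q^2\theta^{-3}\Phi(Z)\le2^{41}(0.55)^{48}=\frac{1.1^{48}}{128}<\frac{e^{4.8}}{128}<1.$$
Also $\gamma=\frac{48}{47}\cdot\frac{1023}{1024}>1.0202$.

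*The general case.* Put $b_0=64\rho^{-1}\ln(1/\rho)$, which exceeds $12$. Choose $b=12\cdot2^k$ in $[b_0,2b_0)$, a power of two $q$ in $[16b,32b)$, and $\theta=1/2$. The function $x^2e^{-\rho x/2}$ decreases for $x\ge4/\rho$, and $4/\rho\le b_0\le64\rho^{-2}$. So (8) gives
$$4q^2\theta^{-3}\Phi(Z)\le2^{16}b^2e^{-\rho b/2}\le2^{16}b_0^2\rho^{32}\le(2\rho)^{28}\le1.$$
Also
$$\gamma\ge\frac{2b-1}{2b-2}>1+\frac1{4b_0}=1+\delta.$$

In either case, apply Theorem 5 with $N=\lceil n/b\rceil$ and exponent $t+3$. Fix the $bN-n$ surplus bits by averaging. Uniformly for $p\in[\rho,1-\rho]$, we obtain the following for large $n$.

> $(*)$ Outside a set of $p$-biased measure at most $n^{-t-2}$, the cube $\vec Q_n$ has a proper separating colouring with at most $(1+o(1))n/\gamma$ colours.

Take $p=w/n$. Then $w$ is the most likely weight, so layer $w$ has measure at least $1/(n+1)$. The measure is uniform on this layer. Hence at most a fraction $(n+1)n^{-t-2}\le n^{-t}$ of the layer is uncoloured.

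The rest of $J(n,w)$ is properly coloured with at most $(1+o(1))n/\gamma$ colours. Its largest colour class has at least $(\gamma-o(1))\binom nw/n$ vertices. Since $\gamma>1+\delta$, both assertions follow. ∎

**Proof of Corollary 2.** A code corrects one error $1\to0$ exactly when no two of its words are joined by an arc of $\vec Q_n$ or have a common in-neighbour. So every colour class in $(*)$ is such a code. Taking $p=1/2$ and $\gamma>1.0202$ gives the bound on $a_n$.

Every independent set of $J(n,\lfloor n/2\rfloor)$ is the set of non-bases of a sparse paving matroid of rank $\lfloor n/2\rfloor$ [1, Lemma 8]. Taking all subsets of a largest independent set gives $\log_2m_n\ge A(n,4,\lfloor n/2\rfloor)$. Now apply Theorem 1.

Finally, take all sets of size $\lfloor n/2\rfloor$, together with a largest independent set of $J(n,\lfloor n/2\rfloor+1)$. No member of this family is properly contained in two others. Theorem 1 gives the bound on $\mathrm{La}(n,V)$, since $\binom n{\lfloor n/2\rfloor+1}=(1-o(1))\binom n{\lfloor n/2\rfloor}$. ∎

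## 5. What remains open

The gap in (1) is not closed. We now know that
$$1.02<n\,A(n,4,\lfloor n/2\rfloor)\Big/\binom n{\lfloor n/2\rfloor}\le2$$
for large $n$. Theorem 5 turns any better finite seed satisfying (2) into a better asymptotic lower bound.

Our colourings omit a superpolynomially small fraction of the vertices. We have not shown that $\chi(J(n,\lfloor n/2\rfloor))\le(1-c)n$ for some constant $c>0$.
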